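\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{\mathbb{R}}
\newcommand\cE{\mathcal{E}}
\newcommand\cM{\mathcal{M}}
\newcommand\mean[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Non-discrete spectra]{Non-discrete spectra of $p$-Laplace and $p$-Dirichlet-to-Neumann operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the spectrum of the $p$-Laplace operator need not be discrete. For every $1<p<2$ we construct a bounded planar domain on which the Dirichlet eigenvalues of $-\Delta_pu=\lambda|u|^{p-2}u$ have a finite accumulation point. For every $p\neq2$ we construct a bounded planar domain with compact trace on which the eigenvalues of the $p$-Dirichlet-to-Neumann operator fill an interval. We also obtain an interval of Neumann eigenvalues, for every $p\ne2$ and in every dimension $d\ge2$, on a bounded domain with compact Sobolev embedding. No weights or potentials are used.
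\end{abstract}

\maketitle

\section{Introduction}

Energy functionals give a common description of many nonlinear elliptic operators. In the framework of Chill, Hauer and Kennedy \cite{CHK}, an operator is specified by an energy on a space $V$ and a linear map $j$ from $V$ into a space of functions. The Dirichlet and Neumann $p$-Laplace operators and the $p$-Dirichlet-to-Neumann operator \cite{Ha} all arise from the $p$-Dirichlet integral in this way. The model is the linear theory of Arendt and ter Elst \cite{AE}, where compactness of $j$ makes the spectrum discrete, however rough the domain. The paper \cite{CHK} extends the generation and order theory to the nonlinear case, and does not treat spectra. Here we show that discreteness does not extend.

The eigenvalue problem in question is
\[
 -\Delta_pu=\lambda|u|^{p-2}u\quad\text{in }\Omega
\]
with Dirichlet or Neumann boundary conditions. For the $p$-Dirichlet-to-Neumann operator it is
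\[
 \Delta_pu=0\quad\text{in }\Omega,\qquad
 |\nabla u|^{p-2}\partial_\nu u=\lambda|u|^{p-2}u\quad\text{on }\partial\Omega .
\]
On a smooth bounded domain, each of these problems has a closed spectrum, a simple and isolated first eigenvalue, and a sequence of minimax eigenvalues tending to infinity \cite{Le}. For Dirichlet conditions this holds on every bounded domain. Whether the spectrum is discrete when $p\ne2$ and $d\ge2$ is a long-standing question; see Lindqvist \cite{Lin}.

The closest results known to us are the following. Binding and Rynne \cite{BR} found arbitrarily large finite numbers of non-minimax eigenvalues for one-dimensional periodic problems with a potential. Bobkov \cite{Bo} has announced a non-minimax Dirichlet eigenvalue on certain rectangles, for $p$ near $2$. Brasco and Franzina \cite{BF} obtained a non-discrete spectrum on disconnected sets for a different equation, whose right-hand side has homogeneity lower than $p-1$. To our knowledge, no finite accumulation point was known for any of the three problems above when $j$ is compact.

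In Section~\ref{sec:basic} we fix the setting and record some standard facts.

Section~\ref{sec:dirichlet} answers the question negatively for the Dirichlet problem. For every $1<p<2$, the eigenvalues on a suitable bounded planar domain accumulate at a finite point; see Theorem~\ref{thm:D}. The reason is that an eigenfunction with a zero of high order is unstable at every small scale around that zero. Small slits along its nodal lines leave the eigenfunction unchanged, but separate these instabilities from each other. We use the homogeneous solutions of Krol' and Aronsson \cite{Kr,Ar} and a second-order expansion of the energy in the spirit of Tak\'a\v c \cite{Ta}.

Section~\ref{sec:interval} treats the other two operators. For every $p\neq2$ their spectra can contain an interval although $j$ is compact; see Theorem~\ref{thm:I}. The domain is built from rooms and passages, a device used in \cite{HSS} to produce essential spectrum in the non-compact linear case. Each small room has two stable states, an effect related to the non-uniqueness examples of \cite{DEM,FHTT}. Choosing these states independently produces a continuum of critical values, as in Kupka's counterexample to Sard's theorem \cite{Ku}.

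In both theorems, all but finitely many of the eigenvalues we find lie outside the minimax sequence.

\section{The eigenvalue problem and basic properties}\label{sec:basic}

Let $1<p<\infty$, and let $\Omega\subseteq\R^d$ be a bounded domain, that is, a bounded connected open set. We consider three choices of a space $V$, a measure $\mu$ and a map $j:V\to L^p(\mu)$.
\begin{itemize}
\item[(D)] $V=W^{1,p}_0(\Omega)$, $\mu$ is Lebesgue measure, and $j$ is the inclusion.
\item[(N)] $V=W^{1,p}(\Omega)$, $\mu$ is Lebesgue measure, and $j$ is the inclusion.
\item[(S)] $V=W^{1,p}(\Omega)$, $\mu=\mathcal H^{d-1}|_{\partial\Omega}$, and $j$ is the trace.
\end{itemize}
In case (S) our boundary will be locally polygonal except at one point, so the trace is defined $\mu$-almost everywhere. We omit $j$ from the notation and put
\[
 Q_\lambda(v)=\int_\Omega|\nabla v|^p-\lambda\int|v|^p\,d\mu,\qquad
 \mathcal R(v)=\frac{\int_\Omega|\nabla v|^p}{\int|v|^p\,d\mu}.
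\]
A number $\lambda$ is an \emph{eigenvalue} if $Q_\lambda'(v)=0$ for some $v\in V\setminus\{0\}$. The \emph{spectrum} is the set of eigenvalues. For bounded $u=jv$, the equation says that $\lambda|u|^{p-2}u$ belongs to the $j$-subgradient of $\frac1p\int|\nabla v|^p$ at $u$, in the sense of \cite{CHK}.

\begin{lemma}\label{lem:basic}
Assume that $j$ is compact and that $\|\nabla v\|_p+\|v\|_{L^p(\mu)}$ is an equivalent norm on $V$. Let $X\subseteq V$ consist either of the functions invariant under a finite group of rotations preserving $\Omega$, or, if $\Omega=-\Omega$, of the odd functions.
\begin{itemize}
\item[(a)] If $(v_i)$ is bounded in $X$, $\lambda_i\to\lambda$ and $Q'_{\lambda_i}(v_i)\to0$ in $X'$, then a subsequence converges in norm to some $v$ with $Q_\lambda'(v)=0$ in $V'$.
\item[(b)] Let $\mathcal S=\{v\in X:\|v\|_{L^p(\mu)}=1\}$. If $[a,b]$ contains no eigenvalue, there is a homotopy $(\eta_\tau)_{\tau\in[0,1]}$ of $\mathcal S$, starting at the identity, which does not increase $\mathcal R$, fixes $\{\mathcal R\le a\}$ pointwise, and satisfies $\eta_1(\{\mathcal R\le b\})\subseteq\{\mathcal R\le a\}$.
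\end{itemize}
\end{lemma}

\begin{proof}
(a) Pass to a weak limit $v$ and test with $v_i-v$. Compactness of $j$ and uniform convexity give norm convergence. Averaging test functions over the group shows that $Q_\lambda'(v)$ vanishes on all of $V$.

(b) By (a), $\mathcal R|_{\mathcal S}$ satisfies the Palais--Smale condition and its critical values are eigenvalues. The claim is therefore the noncritical interval theorem of \cite{CDM}.
\end{proof}

\section{The Dirichlet $p$-Laplace operator}\label{sec:dirichlet}

\begin{theorem}\label{thm:D}
For every $1<p<2$ there is a bounded domain $\Omega\subseteq\R^2$ whose Dirichlet spectrum contains a bounded, strictly increasing sequence.
\end{theorem}

Throughout this section $1<p<2$, and $B_r$ is the disc of radius $r$ about the origin.

\subsection{A symmetric eigenfunction}

For an integer $k\ge2$ let $\Gamma=\{0<\arg x<\pi/k\}$. By \cite{Kr,Ar} there is a positive $p$-harmonic function $U=|x|^Nf(\arg x)$ in $\Gamma$ which vanishes on $\partial\Gamma$ and is smooth, with non-vanishing gradient, on $\overline\Gamma\setminus\{0\}$. Moreover, $N\to\infty$ as $k\to\infty$. We fix $k$ so that
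\begin{equation}\label{eq:N}
 p+2/N<2 .
\end{equation}

Choose a bounded domain $P\subseteq\Gamma$, symmetric about the bisector of $\Gamma$, such that $P\cap B_1=\Gamma\cap B_1$ and $\partial P\setminus\{0\}$ is smooth. Its rotations $P_0,\dots,P_{2k-1}$ by multiples of $\pi/k$ are called \emph{petals}. Let $\lambda_*$ and $u>0$ be the first Dirichlet eigenvalue and eigenfunction of $P$. Extend $u$ to all petals so that rotation by $\pi/k$ changes its sign.

Since $\lambda_*$ is simple on $P$, the function $u$ is odd across each of the $2k$ rays separating the petals. Points have zero $p$-capacity, so $u$ solves the eigenvalue equation in
\[
 \hat\Omega=B_1\cup\bigcup_lP_l .
\]
For a non-empty open set $F\subseteq(0,1)$ we consider the domain
\[
 \Omega_F=\{x:|x|\in F\}\cup\bigcup_lP_l\subseteq\hat\Omega .
\]
On each of these domains, $u$ is a Dirichlet eigenfunction. Let $\delta(x)$ be the distance from $x$ to the boundary of its petal.

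\begin{lemma}\label{lem:u}
On the petals, $\nabla u\neq0$ almost everywhere, and
\begin{equation}\label{eq:u}
 c|x|^{N-1}\delta(x)\le|u(x)|\le C|x|^N,\qquad|\nabla u(x)|\le C|x|^{N-1}.
\end{equation}
There are arbitrarily small circles about the origin on which $\nabla u\ne0$.
\end{lemma}

\begin{proof}
The critical set is null because $\Delta_pu\neq0$ in the petals \cite{Lou}. The function $u$ is bounded. Away from the origin it is $C^{1,\alpha}$ up to $\partial P$ \cite{Lie} and satisfies Hopf's lemma \cite{Va}, so it is comparable to $\delta$ there. As $u$ is $p$-superharmonic in $P$, comparison gives $u\ge cU$ near the origin.

For the upper bound let $\bar v=U-U^{1+1/N}$. In $G=P\cap B_{r_0}$, with $r_0$ small,
\[
 -\Delta_p\bar v\ge c\,U^{1/N-1}|\nabla U|^p\ge c\,|x|^{1-p}U^{p-1}\ge2\lambda_*\bar v^{p-1}.
\]
Multiply $\bar v$ by a constant so that $u\le\bar v$ on $\partial G$, and put $\xi=((u+\varepsilon)^p-(\bar v+\varepsilon)^p)^+$. Test the equation for $u$ with $\xi/(u+\varepsilon)^{p-1}$ and the inequality for $\bar v$ with $\xi/(\bar v+\varepsilon)^{p-1}$. Subtracting, using Picone's inequality and letting $\varepsilon\to0$ gives $0\le-\lambda_*\int_G(u^p-\bar v^p)^+$. Thus $|u|\le C|x|^N$.

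The functions $u_r(x)=r^{-N}u(rx)$ are therefore locally bounded in $\R^2\setminus\{0\}$, and they solve the eigenvalue equation with $\lambda=r^p\lambda_*$. Interior $C^{1,\alpha}$ estimates \cite{To} give the gradient bound. They also show that, along a sequence $r\to0$, $u_r$ converges in $C^1_{loc}(\R^2\setminus\{0\})$ to a $p$-harmonic function. The limit is not constant, by \eqref{eq:u}, so its critical points are isolated \cite{Ma}. Some circle about the origin avoids them, which proves the last claim.
\end{proof}

Write $Q=Q_{\lambda_*}$. For vectors or scalars $a,b$ put $D(a,b)=|a+b|^p-|a|^p-p|a|^{p-2}a\cdot b$. It is elementary that
\begin{equation}\label{eq:D}
 c(|a|+|b|)^{p-2}|b|^2\le D(a,b)\le C(|a|+|b|)^{p-2}|b|^2 .
\end{equation}
Since $Q(u)=0$ and $Q'(u)=0$, every $w\in W^{1,p}_0(\hat\Omega)$ satisfies
\begin{equation}\label{eq:QEM}
\begin{gathered}
 Q(u+w)=\cE(w)-\lambda_*\cM(w),\\
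 \text{where}\quad\cE(w)=\int D(\nabla u,\nabla w),\quad\cM(w)=\int D(u,w).
\end{gathered}
\end{equation}

\subsection{Instability at small scales}

\begin{lemma}\label{lem:dip}
For all $R\in(0,1/4)$ and $\varepsilon>0$ there is a smooth radial function $w$ with compact support in $B_R\setminus\{0\}$ such that $\|\nabla w\|_p<\varepsilon$,
\[
 Q((u+w)^+)<0\quad\text{and}\quad Q((u+w)^-)<0 .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:u} we can choose non-negative radial functions $\chi,\psi\in C_c^\infty(B_R)$ with disjoint supports such that $\chi\le1$, $\chi=1$ near the origin, $\psi\not\equiv0$, and $\nabla u\neq0$ on the supports of $\nabla\chi$ and $\psi$. Put $v=u+s\chi+\tau\psi$, with $s>0$ small.

We have $|u|\le s$ on a disc of radius $cs^{1/N}$. Hence \eqref{eq:D} and \eqref{eq:QEM} give
\begin{equation}\label{eq:dip}
 Q(v)\le C(s^2+\tau^2)-c\,s^{p+2/N}.
\end{equation}

Next we choose $\tau$ to balance the positive and negative parts. Let $L(v)=|\nabla v|^p-\lambda_*|v|^p$ and $T(v)=Q(v^+)-Q(v^-)$. The functional $T$ is continuous and $T(u)=0$. As the supports are disjoint, $T(v)=T(u+s\chi)+T(u+\tau\psi)$. For any $w$,
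\begin{align*}
 T(u+w)={}&\int\sign(u)\,[L(u+w)-L(u)]\\
 &+\int[\sign(u+w)-\sign(u)]\,L(u+w).
\end{align*}
For $w=s\chi$ both integrals are $O(s)$, because \eqref{eq:u} implies
\[
 \int_{B_R\cap\{|u|\le s\}}|\nabla u|^p\le C\int_0^Rr^{(N-1)p}\,s\,r^{1-N}\,dr\le Cs .
\]
For $w=\tau\psi$, let $I>0$ be the integral of $|\nabla u|^{p-1}\psi$ over the rays. Integration by parts in each petal shows that the first integral is $-2pI\tau+o(\tau)$. The second is taken over strips of width $|\tau|\psi/|\nabla u|+o(\tau)$ along the rays, and equals $2I\tau+o(\tau)$. Thus
\[
 T(v)=O(s)-2(p-1)I\tau+o(\tau).
\]
By the intermediate value theorem, $T(v)=0$ for some $\tau=O(s)$. For small $s$, \eqref{eq:N} and \eqref{eq:dip} then give $Q(v^+)=Q(v^-)=Q(v)/2<0$.

Finally, since $p<2$, we may cut off $v-u$ radially near the origin with an arbitrarily small change in $W^{1,p}$.
\end{proof}

\subsection{Energy barriers}

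Put $e(r)=r^{2+(N-1)p}$. Up to a constant, this bounds the energy of $u$ in $B_r$.

\begin{lemma}\label{lem:barrier}
There is $\rho_*\in(0,1/4)$ with the following property. Let $F\subseteq(0,\rho_*)$ be open, let $0<\rho\le\rho_*$, and suppose that $F\cap[\rho/2,\rho]=\emptyset$. If $w\in W_0^{1,p}(\Omega_F)$ satisfies
\[
 \cE(w)=e(\rho)\qquad\text{and}\qquad\int_{P_l}wu=0\quad\text{for all }l,
\]
then $Q(u+w)\ge0$.
\end{lemma}

\begin{proof}
\emph{1st step: two inequalities.} Let $\Phi(t)=(1+t)^{p-2}t^2$. On a set of bounded measure, H\"older's inequality gives
\begin{equation}\label{eq:holder}
 \|g\|_p^2\le C\int\Phi(|g|)\qquad\text{as long as the integral is bounded.}
\end{equation}
Where $|u|\ge c\delta$, \eqref{eq:D} implies $D(u,w)\le C\delta^{p-2}\Phi(|w|)$. Since $\Phi$ is convex and $t\Phi'(t)\le2\Phi(t)\le2t^2$, the function $\Phi(|w|)$ and its gradient are bounded by $C(w^2+\Phi(|\nabla w|))$. Integrating along curves transversal to the petal boundaries, we obtain
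\begin{equation}\label{eq:collar}
 \int_{A\cap\{\delta<\eta\}}D(u,w)\le C\eta^{p-1}\int\bigl(w^2+\Phi(|\nabla w|)\bigr).
\end{equation}
We use this in two situations. In the first, $A=\hat\Omega\setminus B_R$, the right-hand integral is over $\R^2$, and $C$ depends on $R$. In the second, $u$ is replaced by a rescaling $u_r$, $\delta$ is the distance to the rays, and $A=\{1/2<|x|<1\}$. Then the curves are circles, the right-hand integral is over $A$, and $C$ is independent of $r$.

\emph{2nd step: the mass term near the origin.} We claim that
\begin{equation}\label{eq:inner}
 \int_{B_R}D(u,w)\le CR^pe(\rho)\qquad(\rho\le R\le1/4),
\end{equation}
with $C$ independent of $F$, $\rho$ and $w$.

For $r=2^i\rho\le1/2$, $i\ge0$, put $w_r(x)=r^{-N}w(rx)$ and $\varepsilon_r^2=e(\rho)/e(r)\le1$. On $\{1/4<|x|<1\}$, \eqref{eq:u}, \eqref{eq:D} and \eqref{eq:holder} give
\[
 \int\Phi(|\nabla w_r|)\le C\varepsilon_r^2,\qquad\|\nabla w_r\|_p\le C\varepsilon_r .
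\]
Let $b(r)$ be the mean of $w$ over $A_r=\{r/2<|x|<r\}$. As $w$ vanishes on radial segments crossing $A_\rho$, Poincar\'e's inequality yields
\[
 |b(\rho)|\le C\rho^N,\qquad|b(r)-b(r/2)|\le Cr^N\varepsilon_r .
\]
For fixed $\rho$, the quantity $r^N\varepsilon_r$ is proportional to the positive power $r^{(N-1)(1-p/2)}$. Summing a geometric series gives $|b(r)|\le Cr^N\varepsilon_r$. Hence $\|w_r\|_{L^2(A_1)}\le C\varepsilon_r$, by the embedding $W^{1,p}\subseteq L^2$. Now \eqref{eq:collar} and scaling give
\[
 \int_{A_r}D(u,w)\le Cr^{2+Np}\varepsilon_r^2=Cr^pe(\rho).
\]
In $B_\rho$ we use $D(u,w)\le C|w|^p$, Poincar\'e's inequality, and $|\nabla w|^p\le C(D(\nabla u,\nabla w)+|\nabla u|^p)$. They give
\[
 \int_{B_\rho}D(u,w)\le C\rho^p\int_{B_\rho}|\nabla w|^p\le C\rho^pe(\rho).
\]
Adding these estimates proves \eqref{eq:inner}.

\emph{3rd step: linearisation.} Suppose that the lemma is false. Then there are $F_i\subseteq(0,1/i)$, $\rho_i\le1/i$ and $w_i$ as in the statement with $\lambda_*\cM(w_i)>e_i:=e(\rho_i)$. Since $\nabla u$ is bounded, $\int\Phi(|\nabla w_i|)\le Ce_i$. By \eqref{eq:holder}, the functions $h_i=w_i/\sqrt{e_i}$ are bounded in $W_0^{1,p}(\hat\Omega)$.

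Along a subsequence, $h_i\to h$ weakly in $W^{1,p}$, strongly in $L^2$, and almost everywhere. The trace of $h$ vanishes on every $\partial P_l$. Thus $h|_{P_l}\in W_0^{1,p}(P_l)$ and $\int_{P_l}hu=0$.

By \eqref{eq:inner} and \eqref{eq:collar}, the integral of $D(u,w_i)/e_i$ is at most $CR^p$ over $B_R$, and at most $C_R\eta^{p-1}$ over $\{\delta<\eta\}\setminus B_R$. On the remaining set $|u|$ is bounded below. There the integrand is at most $Ch_i^2$, and it converges almost everywhere to $\frac{p(p-1)}2|u|^{p-2}h^2$. Letting $i\to\infty$, then $\eta\to0$, then $R\to0$, we obtain
\begin{equation}\label{eq:masslimit}
 1\le\tfrac{p(p-1)}2\,\lambda_*\int|u|^{p-2}h^2 .
\end{equation}

Let $\partial_\nu$ and $\partial_\perp$ denote differentiation along and perpendicular to $\nabla u$. The convex functions $\xi\mapsto D(\nabla u,\sqrt{e_i}\,\xi)/e_i$ converge with their derivatives to a quadratic form, uniformly for $|\xi|\le m$ and $|\nabla u|\ge1/m$. Apply their tangent inequalities at $\xi=\nabla h$ on the set $\{|\nabla h|\le m,\ |\nabla u|\ge1/m\}$. Letting $i\to\infty$ and then $m\to\infty$ gives
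\begin{equation}\label{eq:energylimit}
 \tfrac p2\int|\nabla u|^{p-2}\bigl((p-1)(\partial_\nu h)^2+(\partial_\perp h)^2\bigr)\le1 .
\end{equation}

\emph{4th step: conclusion.} Let $h^{(m)}$ be the truncation of $h$ at height $m$. In each petal, test the equation for $|u|$ with $(h^{(m)})^2/(|u|+\varepsilon)$ and complete the square. Letting $\varepsilon\to0$ and $m\to\infty$, Fatou's lemma gives
\[
 \lambda_*\int|u|^{p-2}h^2+\int|\nabla u|^{p-2}\Bigl(\partial_\nu h-\frac hu|\nabla u|\Bigr)^2\le\int|\nabla u|^{p-2}(\partial_\nu h)^2 .
\]
Together with \eqref{eq:masslimit} and \eqref{eq:energylimit}, this forces $\partial_\perp h=0$ and $\partial_\nu h=h|\nabla u|/u$ almost everywhere. So $h/u$ is constant on each petal. By orthogonality $h=0$, which contradicts \eqref{eq:masslimit}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:D}}

Put
\[
 \ell(v)=\int v|u|,\qquad a(v)=\int vu\Big/\int u^2,
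\]
so that $\ell(u)=0$ and $a(u)=1$. For $\rho>0$ define the cone
\[
 \mathcal B_\rho=\{v:\ \ell(v)=0,\ a(v)>0,\ \cE(v/a(v)-u)<e(\rho)\}.
\]

\emph{1st step: the domain.} Let $\rho_1=\rho_*$. Given $\rho_n$, apply Lemma~\ref{lem:dip} with $R=\rho_n/2$ to obtain $v_n=u+w_n$. Along the segment $(1-t)v_n^+-tv_n^-$, $0\le t\le1$, we have $Q<0$, and $\ell$ vanishes exactly once. If $\varepsilon$ is small, that zero is close to $u/2$ and so lies in $\mathcal B_{\rho_n}$. Now choose $\rho_{n+1}<\rho_n/4$ so that $w_n$ is supported in $\{\rho_{n+1}<|x|<\rho_n/2\}$. Finally set
\[
 \Omega=\Omega_F,\qquad F=\bigcup_{n\ge1}(\rho_{n+1},\rho_n/2).
\]
Let $X\subseteq W^{1,p}_0(\Omega)$ consist of the functions invariant under rotation by $2\pi/k$, and let $\mathcal S$ be as in Lemma~\ref{lem:basic}. Each $v_n$ belongs to $X$.

\emph{2nd step: separation.} Let
\[
 \mathcal Z=\{v\in\mathcal S:\ell(v)=0,\ \mathcal R(v)<\lambda_*\}.
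\]
The set $\mathcal Z\cap\mathcal B_{\rho_n}$ is clearly open in $\mathcal Z$. We show that it is also closed in $\mathcal Z$.

By \eqref{eq:holder}, $v/a(v)$ is bounded on $\mathcal B_{\rho_n}$. Hence a limit point $v\in\mathcal Z$ has $a(v)>0$, and $w=v/a(v)-u$ satisfies $\cE(w)\le e(\rho_n)$. Also $\int wu=\int w|u|=0$, which by invariance implies $\int_{P_l}wu=0$ for every $l$. Since $Q(u+w)<0$, Lemma~\ref{lem:barrier} excludes $\cE(w)=e(\rho_n)$. So $v\in\mathcal B_{\rho_n}$.

Inequality \eqref{eq:holder} also shows that
\begin{equation}\label{eq:level}
 \inf\{\mathcal R(v):v\in X\cap\mathcal B_{\rho_n}\}\longrightarrow\lambda_*\qquad(n\to\infty).
\end{equation}

\emph{3rd step: linking.} Let $g\ge0$ minimise $\mathcal R$ on $\mathcal S$. Then $\mathcal R(g)<\lambda_*$. Suppose that, for some $\alpha\in(\mathcal R(g),\lambda_*)$, the interval $[\alpha,\lambda_*)$ contains no eigenvalue. By \eqref{eq:level} we can fix $n$ such that $\mathcal R>\alpha$ on $X\cap\mathcal B_{\rho_n}$.

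For non-negative $f_0,f_1\in\mathcal S$, the continuous path $((1-t)f_0^p+tf_1^p)^{1/p}$ stays in $\mathcal S$, and $\mathcal R$ is convex along it \cite{DS}. Use such paths to join $g$ to $v_n^+/\|v_n^+\|_p$, and $-v_n^-/\|v_n^-\|_p$ to $-g$. Between them insert the normalised segment from the 1st step. The result is a path $\gamma:[0,1]\to\mathcal S$ from $g$ to $-g$ with $b:=\max\mathcal R\circ\gamma<\lambda_*$. On this path $\ell$ has exactly one zero, which lies in $\mathcal B_{\rho_n}$.

Let $\eta$ be the homotopy of Lemma~\ref{lem:basic} for $[\alpha,b]$. The continuous function $(t,\tau)\mapsto\ell(\eta_\tau\gamma(t))$ on $[0,1]^2$ is positive for $t=0$ and negative for $t=1$. Its zero set therefore contains a connected set meeting both $\{\tau=0\}$ and $\{\tau=1\}$. The image of this set is a connected subset of $\mathcal Z$ which meets $\mathcal B_{\rho_n}$. By the 2nd step it is contained in $\mathcal B_{\rho_n}$. But at $\tau=1$ we have $\mathcal R\le\alpha$, a contradiction.

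Thus every interval $[\alpha,\lambda_*)$ contains an eigenvalue. \qed

\section{The $p$-Dirichlet-to-Neumann and Neumann operators}\label{sec:interval}

\begin{theorem}\label{thm:I}
Let $1<p<\infty$, $p\neq2$. In each of the cases \textup{(N)} and \textup{(S)} there is a bounded domain $\Omega\subseteq\R^2$, whose boundary has finite length and is locally polygonal except at one point, such that $j$ is compact and the spectrum contains an interval of positive length. In case \textup{(N)}, the last two properties also hold for $\Omega\times(0,1)^{d-2}$, for every $d\ge3$.
\end{theorem}

We treat both cases together, putting $\kappa=2$ in case (N) and $\kappa=1$ in case (S).

\subsection{A bistable element}

Consider a unit mass at potential $z$, joined to the potentials $1$ and $-1$ by conductances $c_1$ and $c_2$. Its energy is
\[
 \psi_\lambda(z)=c_1|z-1|^p+c_2|z+1|^p-\lambda|z|^p .
\]

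\begin{lemma}\label{lem:type}
Let $\lambda\in(0,1]$ and $c_1\ge2$. There are $c_2>0$ and a closed half-line $J$ with endpoint $\zeta\in\{0,1\}$ such that
\begin{equation}\label{eq:type}
 \min_\R\psi_\lambda<\min_J\psi_\lambda<\psi_\lambda(\zeta).
\end{equation}
\end{lemma}

\begin{proof}
If $p<2$, take $c_2=c_1$ and $\zeta=0$. Then $\psi_\lambda(z)=\psi_\lambda(0)-\lambda|z|^p+O(z^2)$. If $p>2$, take $c_2=2^{1-p}\lambda$ and $\zeta=1$. Then $\psi_\lambda'(1)=0$ and $\psi_\lambda''(1)=-p(p-1)\lambda/2$.

In both cases $\zeta$ is a strict local maximum and $\psi_\lambda$ is coercive. So the minima to the left and to the right of $\zeta$ are both smaller than $\psi_\lambda(\zeta)$. The left minimum is attained at some $z_-\in(-1,\zeta)$, because $\psi_\lambda'<0$ on $(-\infty,-1]$.

If the two minima are equal, increase $c_2$ by a small $\varepsilon$. The right minimum grows by at least $\varepsilon(1+\zeta)^p$ and the left one by at most $\varepsilon(1+z_-)^p$, so they now differ. Let $J$ be the side with the larger minimum.
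\end{proof}

We call $(c_1,c_2,J)$ a \emph{type}. The conditions \eqref{eq:type} are open in $\lambda$. For each integer $K\ge2$, finitely many types with $c_1=K$ therefore cover all $\lambda\in[1/K,1]$, with a uniform gap in both inequalities.

By letting a non-decreasing sequence $K(n)$ tend to infinity slowly enough, we obtain, for all large $n$, a list $\mathcal T_n$ of at most $\log n$ types with these properties:
\begin{itemize}
\item $c_1=K(n)\le\log n$ and $1/\log n\le c_2\le\log n$ for every type in $\mathcal T_n$;
\item every $\lambda\in[1/K(n),1]$ is \emph{served} by a type in $\mathcal T_n$, meaning that both gaps in \eqref{eq:type} are at least $1/\log n$.
\end{itemize}
Since $\psi_\lambda(z)\ge c|z|^p-C$ and $\psi_\lambda(\zeta)\le C\log n$, the gaps are at most $C\log n$. For the same reason, the minimisers in \eqref{eq:type} satisfy $|z|^p\le C\log n$.

\subsection{The domain}

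Let $r_n=2^{-n}$. For $n\ge1$ define the \emph{hub} $H_n$ and the \emph{neck} $N_n$ by
\[
 H_n=(r_n,\tfrac32r_n)\times(-r_n,r_n),\qquad
 N_n=[\tfrac34r_n,r_n]\times(-\tfrac{r_n}{8n},\tfrac{r_n}{8n}).
\]
The neck consists of $n$ squares and joins $H_n$ to $H_{n+1}$.

Fix a large integer $n_0$. For every $n\ge n_0$ we join $H_n$ to $-H_n$ by $n$ \emph{rungs}, giving each type in $\mathcal T_n$ to at least $\lfloor n/\log n\rfloor$ of them. Put $\ell_n=r_n^p$. The $i$-th rung, $0\le i<n$, contains the \emph{chamber}
\[
 (-r_n+\ell_n,\,r_n-\ell_n)\times(y_i,\,y_i+\tfrac{r_n}{8n}),\qquad y_i=(\tfrac58+\tfrac i{4n})r_n .
\]
Let $s_n$ be the area of a chamber in case (N), and its perimeter in case (S). Then $cr_n^\kappa/n\le s_n\le Cr_n^\kappa$.

At its mid-height, the chamber is joined to $H_n$ and to $-H_n$ by two horizontal rectangles, called \emph{links}. They have length $\ell_n$ and respective thickness
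\[
 t=c_1s_n\ell_n^{p-1}\qquad\text{and}\qquad t=c_2s_n\ell_n^{p-1}.
\]
The two short sides of a link are its \emph{windows}, and they belong to the link.

Let $\Omega$ be the union of all hubs, necks and rungs, together with their images under $x\mapsto-x$. This is a bounded domain. Its boundary has finite length and is locally polygonal away from the origin.

From now on, $C$ denotes constants independent of $n$ and $n_0$. The symbol $\omega_n$ denotes any bound of the form $Cr_n^\varepsilon$ with $\varepsilon>0$ likewise independent, so it absorbs powers of $n$. Up to powers of $n$ we have $t/\ell_n=r_n^{\kappa-1+(p-1)^2}$ and $r_n^\kappa t^{p-2}=(t/\ell_n)^{p-1}$. Hence
\[
 t/\ell_n+\ell_n/r_n+r_n^{\kappa+p-2}+r_n^\kappa t^{p-2}\le\omega_n .
\]

Let $T_n$ be the union of all pieces with index at least $n$. For $v\in W^{1,p}(\Omega)$ write $\mean vA$ for the mean over $A$, and put
\[
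 a_n=\mean v{H_n},\qquad e_n=\int_{T_n}|\nabla v|^p .
\]

We use the Poincar\'e and trace inequalities on rectangles in the following forms. All pieces have index $n$. If $R$ is one of the squares of $N_n$, then
\begin{equation}\label{eq:P1}
 |a_{n+1}-a_n|^p+|\mean vR-a_n|^p\le Cn^Cr_n^{p-2}e_n .
\end{equation}
If $W$ is a window on a hub or chamber $A$, a chain of squares of doubling size gives
\begin{equation}\label{eq:P2}
 |\mean vW-\mean vA|^p\le Cn^C(t^{p-2}+r_n^{p-2})e_n\le\omega_nr_n^{-\kappa}e_n .
\end{equation}
If $A$ is a hub, neck or chamber, and $L$ is a link with window $W$, then
\begin{equation}\label{eq:P3}
\begin{gathered}
 \int_{\overline A}|v-\mean vA|^p\,d\mu\le\omega_ne_n,\\
 \int_{\overline L}|v|^p\,d\mu\le\omega_n\bigl(r_n^\kappa|\mean vW|^p+e_n\bigr).
\end{gathered}
\end{equation}
For the last bound in case (S), combine
\[
 \int_{\partial L}|v|^p\le Ct^{-1}\int_L|v|^p+Ct^{p-1}\int_L|\nabla v|^p
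\]
with $\int_L|v-\mean vW|^p\le C\ell_n^p\int_L|\nabla v|^p$. Finally, let $W,W'$ be two cross-sections of a link with parameter $c_i$, and let $L'$ be the part between them. Jensen's inequality gives
\begin{equation}\label{eq:P4}
 \int_{L'}|\nabla v|^p\ge c_is_n|\mean vW-\mean v{W'}|^p .
\end{equation}

\begin{lemma}\label{lem:compact}
There is a sequence $\eta_n\to0$, independent of $n_0$, such that
\begin{equation}\label{eq:tail}
 \int_{\overline{T_n}}|v|^p\,d\mu\le\eta_ne_n+Cn^Cr_n^\kappa\bigl(|a_n|^p+|\mean v{-H_n}|^p\bigr).
\end{equation}
The assumptions of Lemma~\ref{lem:basic} on $j$ and on the norm are satisfied.
\end{lemma}

\begin{proof}
For a chamber $A$ of index $m$ with right link $L$, \eqref{eq:P2} and \eqref{eq:P4} give
\[
 s_m|\mean vA|^p\le Cs_m|a_m|^p+\frac C{K(m)}\int_L|\nabla v|^p+\omega_me_m .
\]
Mirror images are treated in the same way. By \eqref{eq:P1}, for $m\ge n$,
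\[
 |a_m|^p\le C|a_n|^p+Cm^C(r_m^{p-2}+r_n^{p-2})e_n .
\]
Summing over all pieces and using \eqref{eq:P3} proves \eqref{eq:tail}, with $\eta_n=C/K(n)+\omega_n$. In case (S) the same proof also applies to Lebesgue measure.

Again by \eqref{eq:P1}, $|a_n|^p\le Cn^C(1+r_n^{p-2})\|v\|_{W^{1,p}}^p$. Consequently
\begin{equation}\label{eq:tight}
 \int_{\overline{T_n}}|v|^p\,d\mu+\int_{T_n}|v|^p\,dx\le o(1)\,\|v\|^p_{W^{1,p}(\Omega)}\qquad(n\to\infty).
\end{equation}
The rest of $\Omega$ is a finite union of rectangles. Thus $W^{1,p}(\Omega)$ maps compactly into both $L^p(\mu)$ and $L^p(\Omega)$. The equivalence of norms follows because $\Omega$ is connected.
\end{proof}

\subsection{Constrained minimisers}

Let $X$ be the space of odd functions in $W^{1,p}(\Omega)$. Its elements satisfy $\mean v{-H_n}=-a_n$. Let $\lambda_0>0$ be the minimum of $\mathcal R$ on $X\setminus\{0\}$.

Define $v_0\in X$ to be $1$ on all $H_n$ and $N_n$, equal to $\zeta$ on each upper chamber, and affine on the links. Then
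\[
 e_n(v_0)\le Cn^Cr_n^\kappa\quad(n\ge n_0),\qquad
 \lambda_0\le C\,e_1(v_0)\le Cn_0^Cr_{n_0}^\kappa .
\]
Let $\lambda\in[\lambda_0,2\lambda_0]$. If $n_0$ is large, then $\lambda\le1$, and \eqref{eq:tail} with $n=1$ gives
\begin{equation}\label{eq:coercive}
 Q_\lambda(v)\ge\tfrac12e_1(v)-C\lambda|a_1(v)|^p\qquad(v\in X).
\end{equation}

Call a rung in the upper half-plane \emph{usable} if its type serves $\lambda$. For such a rung $G$, with index $n$ and chamber $A$, put $z_G(v)=\mean vA/a_n(v)$. We say that $v$ satisfies the \emph{constraint at $G$} if
\[
 \pm\bigl(\mean vA-\zeta a_n(v)\bigr)\ge0,
\]
where the sign is $+$ for $J=[\zeta,\infty)$ and $-$ for $J=(-\infty,\zeta]$. When $a_n>0$, this means $z_G(v)\in J$.

For a finite set $S$ of usable rungs define
\[
 m_\lambda(S)=\min\{Q_\lambda(v):v\in X,\ a_1(v)=1,\ v\text{ satisfies the constraints in }S\}.
\]
The function $v_0$ is admissible. By \eqref{eq:coercive} and Lemma~\ref{lem:compact} the minimum is attained, and every minimiser has
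\begin{equation}\label{eq:e1}
 e_1\le Cn_0^Cr_{n_0}^\kappa .
\end{equation}

\begin{lemma}\label{lem:decay}
There is $\beta>0$ such that, if $n_0$ is large enough, every minimiser satisfies
\[
 |a_n-1|\le\tfrac12\qquad\text{and}\qquad e_n\le n^\beta r_n^\kappa\qquad(n\ge n_0).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:P1} and \eqref{eq:e1}, $|a_{n_0}-1|\le\omega_{n_0}$. The energy bound holds at $n_0$ if $\beta$ is large.

Suppose that both bounds hold up to $n$. By \eqref{eq:P1}, $|a_{m+1}-a_m|\le m^\beta\omega_m$ for $n_0\le m\le n$. Hence $|a_{n+1}-1|\le1/2$, provided that $n_0$ is large in terms of $\beta$.

One of the squares $R$ of $N_n$ carries energy at most $e_n/n$. Its mean $b=\mean vR$ satisfies $|b|\le2$. Define an odd competitor $v'$ as follows. It equals $bv_0$ on $T_{n+1}$ and on the part of $N_n$ to the left of $R$. Across $R$ it interpolates between $b$ and $v$ by a linear cut-off. Apart from the mirror images of these changes, it equals $v$.

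The function $v'$ is admissible. Minimality, Poincar\'e's inequality in $R$, \eqref{eq:P3} and \eqref{eq:tail} give
\[
 e_{n+1}\le\frac Cn\,e_n+Cn^Cr_n^\kappa+\eta_{n+1}e_{n+1}+\omega_ne_n ,
\]
with constants independent of $\beta$. For large $n_0$ it follows that $e_{n+1}\le C(n^{\beta-1}+n^C)r_n^\kappa$. Fixing first $\beta$ and then $n_0$ large enough closes the induction.
\end{proof}

\begin{lemma}\label{lem:surgery}
Let $v$ be a minimiser, let $G$ be a usable rung of index $n$, and let $|z'|^p\le C\log n$. There is $v'\in X$, equal to $v$ outside $G\cup-G$, such that $z_G(v')=z'$ and
\[
 Q_\lambda(v')-Q_\lambda(v)\le2s_na_n^p\bigl(\psi_\lambda(z')-\psi_\lambda(z_G(v))+\omega_n\bigr).
\]
\end{lemma}

\begin{proof}
Put $z=z_G(v)$. By Lemma~\ref{lem:decay}, $e_n\le Cn^Cs_n$. Therefore \eqref{eq:P2} and \eqref{eq:P4} give $|z|\le Cn^C$.

Consider the right link, and let $M=\lfloor(\ell_n/t)^{1/2}\rfloor$. Among its first $M$ squares of side $t$, counted from the hub, there is a square $R$ with energy at most $e_n/M\le\omega_ns_n$. On any cross-section within distance $Mt$ of the hub, the mean of $v$ differs from the window mean by at most
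\[
 \bigl((Mt)^{p-1}t^{-1}e_n\bigr)^{1/p}\le Cn^C(Mt/\ell_n)^{(p-1)/p}\le\omega_n .
\]
By \eqref{eq:P2}, all these means, and hence $\mean vR$, are within $\omega_n$ of $a_n$.

Keep $v$ between the hub and $R$. Across $R$, interpolate from $v$ to $\mean vR$ by a linear cut-off. On the rest of the link continue affinely to the value $a_nz'$. On the modified part, the energy of $v'$ is at most
\[
 s_n\bigl(c_1a_n^p|z'-1|^p+\omega_n\bigr).
\]
By \eqref{eq:P4} and \eqref{eq:P2}, the energy of $v$ there is at least $s_n(c_1a_n^p|z-1|^p-\omega_n)$.

Treat the left link in the same way, with $-a_n$ and $c_2$ in place of $a_n$ and $c_1$. Put $v'=a_nz'$ on the chamber, and extend oddly. By \eqref{eq:P3},
\[
 \int_{\overline G}|v|^p\,d\mu\le s_n(a_n^p|z|^p+\omega_n),\qquad
 \int_{\overline G}|v'|^p\,d\mu\ge s_n(a_n^p|z'|^p-\omega_n).
\]
Adding the contributions of $G$ and $-G$ proves the claim.
\end{proof}

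We now fix $n_0$ so large that Lemma~\ref{lem:decay} applies and the error $\omega_n$ in Lemma~\ref{lem:surgery} is smaller than $1/(2\log n)$ for all $n\ge n_0$.

\begin{lemma}\label{lem:switch}
Let $S$ be a finite set of usable rungs.
\begin{itemize}
\item[(a)] Every minimiser $v$ for $S$ satisfies $Q_\lambda'(v)\xi=p\,m_\lambda(S)\,a_1(\xi)$ for all $\xi\in X$.
\item[(b)] If $G\notin S$ is a usable rung of index $n$, then
\[
 \frac{c\,s_n}{\log n}\le m_\lambda(S\cup\{G\})-m_\lambda(S)\le Cs_n\log n .
\]
\end{itemize}
\end{lemma}

\begin{proof}
The modification in Lemma~\ref{lem:surgery} changes neither $a_1$ nor the constraints at other rungs.

(a) Suppose that $z_G(v)=\zeta$ for some $G\in S$. Choosing $z'$ to minimise $\psi_\lambda$ on $J$ would then lower $Q_\lambda$ strictly. So all the finitely many constraints are strict, and $Q_\lambda'(v)$ is a multiple of $a_1$ on $X$. Testing with $v$ identifies the multiplier.

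(b) For the upper bound, modify a minimiser for $S$, with $z'$ minimising $\psi_\lambda$ on $J$. For the lower bound, modify a minimiser for $S\cup\{G\}$, with $z'$ minimising $\psi_\lambda$ on $\R$. In both cases use $1/\log n\le\min_J\psi_\lambda-\min_\R\psi_\lambda\le C\log n$ and $1/2\le a_n\le3/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:I}}

Choose $n_1\ge n_0$ with $1/K(n_1)\le\lambda_0$. For each $\lambda\in[\lambda_0,2\lambda_0]$ and each $n\ge n_1$, there are at least $\lfloor n/\log n\rfloor$ usable rungs of index $n$. Enumerate the usable rungs of index at least $n_1$ as $G_1,G_2,\dots$, in order of increasing index. Let $\delta_i$ and $\Delta_i$ be the lower and upper bounds in Lemma~\ref{lem:switch}(b) for $G_i$, and put
\[
 \sigma_i=\sum_{l>i}\delta_l .
\]
Then $\sigma_i\to0$, and $\sigma_0$ has a positive lower bound independent of $\lambda$. Since $s_{n+1}\ge s_n/8$ and $n/(\log n)^3\to\infty$, we may enlarge $n_1$, independently of $\lambda$, so that the rungs of the next index alone ensure
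\begin{equation}\label{eq:kakeya}
 \Delta_i\le\sigma_i\qquad(i\ge1).
\end{equation}

By \eqref{eq:coercive}, a minimiser of $\mathcal R$ on $X\setminus\{0\}$ has $a_1\ne0$. Thus $m_\lambda(\emptyset)\le0$. On the other hand, $Q_{\lambda_0}\ge0$ on $X$ and our minimisers are uniformly bounded, so $m_\lambda(\emptyset)\ge-C(\lambda-\lambda_0)$. Hence there is $\varepsilon\in(0,\lambda_0)$ such that
\[
 -\sigma_0\le m_\lambda(\emptyset)\le0\qquad\text{for all }\lambda\in[\lambda_0,\lambda_0+\varepsilon].
\]

Fix such a $\lambda$. We apply the classical greedy argument for subsums of a series. Put $S_0=\emptyset$. Let $S_i=S_{i-1}\cup\{G_i\}$ if $m_\lambda(S_{i-1}\cup\{G_i\})\le0$, and let $S_i=S_{i-1}$ otherwise. We claim that
\[
 -\sigma_i\le m_\lambda(S_i)\le0\qquad(i\ge0).
\]
The upper bound holds by construction. If $G_i$ is added, then by induction $m_\lambda(S_i)\ge-\sigma_{i-1}+\delta_i=-\sigma_i$. If it is not added, then $m_\lambda(S_i)>-\Delta_i\ge-\sigma_i$ by \eqref{eq:kakeya}. This proves the claim, and so $m_\lambda(S_i)\to0$.

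Let $v_i$ be a minimiser for $S_i$. The sequence $(v_i)$ is bounded, and $Q_\lambda'(v_i)\to0$ in $X'$ by Lemma~\ref{lem:switch}(a). By Lemma~\ref{lem:basic}(a), a subsequence converges to a solution $v$ of $Q_\lambda'(v)=0$. As $a_1(v)=1$, this solution is not zero. Hence every $\lambda\in[\lambda_0,\lambda_0+\varepsilon]$ is an eigenvalue.

In case (N), extending an eigenfunction constantly in the new variables gives an eigenfunction on $\Omega\times(0,1)^{d-2}$. Integrating \eqref{eq:tight} over those variables shows that the Sobolev embedding remains compact. \qed

\begin{remark}
(a) In case (S) the energy space is $W^{1,p}(\Omega)$. The Dirichlet-to-Neumann example in \cite{CHK} uses Maz'ya's completion of functions continuous on $\overline\Omega$. The two spaces need not agree on rough domains, and we make no claim about the latter.

(b) Both constructions use a boundary point near which the domain is not Lipschitz. They do not decide whether the spectrum is discrete on Lipschitz or smooth domains. For Dirichlet conditions, the cases $p>2$ and $d\ge3$ are also not settled here.
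\end{remark}

\end{document}
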